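\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[The Calkin algebras of $\ell_1$ and $L_1$]{On the automorphisms of the Calkin algebras of $\ell_1$ and $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

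\begin{abstract}
We prove in ZFC that all automorphisms of the Calkin algebra of $\ell_1$ are inner. For Hilbert space this statement is independent of ZFC. More generally, if a separable Banach space $X$ is isomorphic to $\ell_1(X)$ and $Y$ contains a complemented copy of $\ell_1$, then every algebra isomorphism between the Calkin algebras of $X$ and $Y$ is implemented by a Fredholm operator. This applies to $L_1[0,1]$ and to the trace class. We obtain a parallel result for weak Calkin algebras.
\end{abstract}

\maketitle

\section{Introduction}

Given a Banach space $X$, its \emph{Calkin algebra} is the quotient $\cQ(X)=\cB(X)/\cK(X)$ of the bounded operators on $X$ by the compact ones. By a theorem of M. Eidelheit (\cite{Ei}), every algebra isomorphism $\cB(X)\to\cB(Y)$ is implemented by an isomorphism $X\to Y$. His proof rests on rank one operators, and these vanish in the quotient. Whether $\cQ(\ell_2)$ has outer automorphisms was asked by L. Brown, R. Douglas and P. Fillmore (\cite{BDF}), and the answer depends on the axioms of set theory. N. C. Phillips and N. Weaver constructed outer automorphisms from the Continuum Hypothesis (\cite{PW}), while I. Farah showed that the Open Colouring Axiom makes all $^*$-automorphisms inner (\cite{Fa}). We refer to \cite{FGVV} for the theory which grew out of these results. Very recently, it was proved in ZFC that automorphisms of $\cQ(\ell_2)$ at least preserve the Fredholm index (\cite{Ind}).

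In this paper we address the problem of outer automorphisms for other classical Banach spaces. Some restriction on the space is needed: P. Motakis realized $C(K)$ as a Calkin algebra for every compact metric space $K$ (\cite{Mo}), and every nontrivial automorphism of $C(K)$ is outer. For $1<p<\infty$, the work of M. Boedihardjo (\cite{Bo}) shows that $\cQ(\ell_p)$ shares much of the separable structure of $\cQ(\ell_2)$. We are not aware of an earlier description in ZFC of the automorphisms of the Calkin algebra of any $\ell_p$ or $L_p$. It turns out that for $p=1$ the problem has a complete answer which requires no additional axioms.

Throughout, isomorphisms of algebras are only assumed to be linear and multiplicative, and an automorphism is \emph{inner} if it is conjugation by an invertible element. The following should be compared with \cite{PW} and \cite{Fa}.

\begin{theorem}\label{ThmL1}
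Every automorphism of $\cQ(\ell_1)$ is inner.
\end{theorem}

From this we derive a version of Eidelheit's theorem for Calkin algebras. We write $\ell_1(X)$ for the $\ell_1$-sum of countably many copies of $X$.

\begin{theorem}\label{ThmIso}
Let $X$ be a separable Banach space which is isomorphic to $\ell_1(X)$, and let $Y$ be a Banach space containing a complemented copy of $\ell_1$. For every algebra isomorphism $\Phi\colon\cQ(X)\to\cQ(Y)$ there is a Fredholm operator $T\colon X\to Y$ such that, modulo compact operators,
\[
\Phi(a)=TaT^{-1}\quad\text{for all }a\in\cQ(X).
\]
\end{theorem}

The hypothesis on $X$ holds for $\ell_1$, for $L_1[0,1]$, for the trace class operators on $\ell_2$, and for $\ell_1(E)$ whenever $E$ is separable. In particular, every separable Banach space is complemented in a space to which the next corollary applies.

\begin{corollary}\label{CorIso}
Let $X$ and $Y$ be as in Theorem \ref{ThmIso}.
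\begin{enumerate}
\item Every automorphism of $\cQ(X)$ is inner, and hence preserves the Fredholm index.
\item The algebras $\cQ(X)$ and $\cQ(Y)$ are isomorphic if and only if the Banach spaces $X$ and $Y$ are isomorphic.
\end{enumerate}
\end{corollary}

For $L_1[0,1]$ it is also natural to divide by the ideal $\cW$ of weakly compact operators. The same method covers this quotient.

\begin{theorem}\label{ThmWeak}
Let $X$ and $Y$ be separable Banach spaces which are isomorphic to $\ell_1(X)$ and $\ell_1(Y)$, respectively. Every algebra isomorphism $\cB(X)/\cW(X)\to\cB(Y)/\cW(Y)$ is implemented by an operator $X\to Y$ which is invertible modulo weakly compact operators. In particular, all automorphisms of $\cB(X)/\cW(X)$ are inner.
\end{theorem}

By D. Voiculescu's theorem (\cite{Vo}), every countable subset of $\cQ(\ell_2)$ has a large relative commutant. This is the room which transfinite constructions of outer automorphisms need. Our last result says that $\cQ(\ell_1)$ leaves no such room.

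\begin{corollary}\label{CorCountable}
There is a countable set $\mathcal D\subseteq\cQ(\ell_1)$ such that the identity is the only automorphism fixing $\mathcal D$ pointwise. The only elements of $\cQ(\ell_1)$ commuting with $\mathcal D$ are the scalars.
\end{corollary}

We adopt the Banach algebraic point of view of B. M. Braga and A. Vignati on $\ell_p$ uniform Roe algebras (\cite{BV}). They obtain rigidity from the Banach algebra structure alone, by replacing orthogonality with averages over signs and by reading off the implementing operator from the corner of a rank one idempotent. We too use averages over signs, to build intertwiners modulo the compacts, and our use of a corner isomorphic to $\cQ(\ell_1)$ resembles their use of the rank one corner. They also point out a peculiarity of $p=1$: the operator which adds up all coordinates of a vector has rank one, yet is far from every finite matrix (\cite[\S2]{BV}). Summation operators of this kind are the reason our theorems hold. In \S\ref{SubDef} we combine them with property (T) to show that every automorphism of $\cQ(\ell_1)$ is automatically definable on the diagonal. In \S\ref{SubFix} and \S\ref{SecIso} they remove the remaining obstructions to innerness. They are unbounded on $\ell_p$ for $p>1$, and we make no claim about those spaces.

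Several other ingredients have precedents. Property (T) was brought to bear on operators on $\ell_1$, by taking square roots, by N. Ozawa (\cite{Oz}), and a different property (T) argument is used in \cite{Ind}. Passing from a definable automorphism to a continuous lifting is the method of B. Veli\v{c}kovi\'c (\cite{Ve}) and Farah (\cite{Fa}). An earlier instance of rigidity in ZFC for a quotient of this type is the theorem of J. Alperin, J. Covington and D. Macpherson on the symmetric group modulo finitary permutations (\cite{ACM}).

\section{Preliminaries}\label{SecPrelim}

Scalars are complex and $\N=\{0,1,2,\dots\}$. For Banach spaces $E$ and $F$ we put $\cQ(E,F)=\cB(E,F)/\cK(E,F)$. Composition of operators passes to these quotients. We use the same letter for an operator and for its class, and we say that the operator \emph{lifts} the class. An equation involving a map $\Phi$ between quotients is an equation between classes. For operators $a$ and $b$, we write $a\sim b$ if $a-b$ is compact.

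Let $I$ be a countable set. We denote by $(\delta_i)_{i\in I}$ the canonical basis of $\ell_1(I)$. Elements of $\ell_\infty(I)$, such as the characteristic functions $\chi_A$, act on $\ell_1(I)$ as diagonal operators. On $\ell_1=\ell_1(\N)$ we put $P_N=\chi_{[0,N)}$. The vectors $a\delta_j$ are the \emph{columns} of an operator $a$ defined on $\ell_1(I)$, and $a(i,j)=(a\delta_j)(i)$ are its matrix entries when the range is also an $\ell_1$-space. We use the following facts without further comment.
\begin{itemize}
\item Every bounded family of columns defines an operator $a$, and $\|a\|=\sup_j\|a\delta_j\|$. This operator is compact if and only if its columns form a relatively compact set.
\item An operator $k\colon E\to\ell_1$ is compact if and only if $\|(1-P_N)k\|\to0$.
\end{itemize}
For each countably infinite set $I$ which we use as an index set, we fix a bijection with $\N$, and so an identification of $\ell_1(I)$ with $\ell_1$. An automorphism of $\cQ(\ell_1)$ then acts on all the spaces $\cQ(\ell_1(I),\ell_1(J))$, compatibly with composition.

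The next lemma collects classical facts.

\begin{lemma}\label{LemmaClassical}
\leavevmode
\begin{enumerate}
\item\label{ItemFactor} If $a\colon E\to\ell_1$ is not compact, there are $b\in\cB(\ell_1)$ and $c\in\cB(\ell_1,E)$ with $bac=1$. In particular, $\cQ(\ell_1)$ is simple.
\item\label{ItemIdem} Every nonzero idempotent of $\cQ(\ell_1)$ is of the form $ip$, where $i,p\in\cQ(\ell_1)$ and $pi=1$.
\item\label{ItemCont} Every automorphism of $\cQ(\ell_1)$ is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{ItemFactor} Take a bounded sequence $(x_n)_n$ such that $(ax_n)_n$ has no convergent subsequence. Passing to differences along a subsequence, we may assume that $(ax_n)_n$ tends to $0$ coordinatewise and is bounded away from $0$ in norm. After passing to a further subsequence, $(ax_n)_n$ is equivalent to the basis of $\ell_1$ and spans a complemented subspace (\cite[Proposition 2.2.1]{AK}). Let $c\delta_n=x_n$, and choose $b$ with $bax_n=\delta_n$.

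\eqref{ItemIdem} If $a^2\sim a$, then the spectrum of $a$ is countable. The Riesz idempotent of $a$ for a suitable small circle around $1$ lifts the class of $a$. If this class is nonzero, the range of the idempotent is an infinite dimensional complemented subspace of $\ell_1$, so it is isomorphic to $\ell_1$ (\cite[Theorem 2.2.4]{AK}).

\eqref{ItemCont} A homomorphism from a Banach algebra onto a semisimple Banach algebra is continuous (\cite{Jo}), and $\cQ(\ell_1)$ is simple and unital.
\end{proof}

\subsection{Averages over signs}
For a countable set $D$, we equip the compact group $\{-1,1\}^D$ with its Haar probability measure. A bounded strongly continuous operator valued map on this group can be integrated vector by vector. Products of such maps are again bounded and strongly continuous.

\begin{lemma}\label{LemmaAverage}
Let $I$ and $J$ be countable sets and let $a,a'\colon\{-1,1\}^D\to\cB(\ell_1(I),\ell_1(J))$ be bounded and strongly continuous. If $a(\eps)\sim a'(\eps)$ for all $\eps$, then $\int a(\eps)\,d\eps\sim\int a'(\eps)\,d\eps$.
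\end{lemma}

\begin{proof}
We may assume that $J=\N$. Put $k=a-a'$. The functions $\eps\mapsto\|(1-P_N)k(\eps)\|$ are lower semicontinuous and uniformly bounded, and they tend to $0$ pointwise. By dominated convergence, $\|(1-P_N)\int k(\eps)\,d\eps\|\to0$.
\end{proof}

The following is an $\ell_1$ version of a theorem of B. Johnson and S. Parrott (\cite{JP}).

\begin{lemma}\label{LemmaJP}
Let $s\colon I\to\N$ and $t\colon J\to\N$ be maps on countable sets. Suppose that $a\colon\ell_1(I)\to\ell_1(J)$ satisfies $\chi_{t^{-1}(A)}a\sim a\chi_{s^{-1}(A)}$ for all $A\subseteq\N$. Then $a\sim a_0$, where $a_0$ is obtained by replacing with $0$ each entry $a(j,i)$ such that $t(j)\neq s(i)$.
\end{lemma}

\begin{proof}
We have $a_0=\int(\eps\circ t)\,a\,(\eps\circ s)\,d\eps$, the integral being over $\{-1,1\}^\N$. Each integrand is a compact perturbation of $a$, so Lemma \ref{LemmaAverage} applies.
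\end{proof}

\subsection{Baire category}\label{SubBaire}
We identify $\cP(\N)$ with the Cantor space. Listing the columns of an operator identifies $\cB(\ell_1)$ with an $F_\sigma$ subset of the Polish space $(\ell_1)^\N$. On bounded sets this gives the strong operator topology. The norm and the algebraic operations are Borel functions, and $\cK(\ell_1)$ is a Borel set. We need three standard results.
\begin{enumerate}
\item[(B1)] If $Z$ is a Polish space and $R\subseteq\cP(\N)\times Z$ is an analytic set all of whose vertical sections are nonempty, then $R$ contains the graph of a Baire measurable function $\cP(\N)\to Z$ (\cite[18.1 and 21.6]{Ke}).
\item[(B2)] A Baire measurable function from $\cP(\N)$ to a separable metric space has a continuous restriction to some comeager set (\cite[8.38]{Ke}).
\item[(B3)] If $\cG\subseteq\cP(\N)$ is comeager, there are disjoint nonempty finite intervals $I_k$ and sets $s_k\subseteq I_k$, for $k\in\N$, such that $\cG$ contains every $A$ with $A\cap I_k=s_k$ for infinitely many $k$ (\cite[Theorem 2.2.4]{BJ}).
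\end{enumerate}

\subsection{Relative property (T)}\label{SubT}
The pair $(\Z^2\rtimes\SL_2(\Z),\Z^2)$ has property (T) (\cite[Theorem 4.2.2]{BHV}). Precisely, there are a finite set $S\subseteq\Z^2\cup\SL_2(\Z)$ and $\kappa>0$ such that, for every unitary representation $u$ of $\Z^2\rtimes\SL_2(\Z)$ without nonzero $\Z^2$-invariant vectors and every vector $\xi$,
\begin{equation}\label{EqT}
\kappa\|\xi\|\leq\max_{s\in S}\|u_s\xi-\xi\|.
\end{equation}
Let $\Omega=(\mathbb Q/\Z)^2$, on which $g\in\SL_2(\Z)$ acts through its inverse transpose. We denote this action by $x\mapsto gx$. The formulas
\[
u_g\delta_x=\delta_{gx}\quad(g\in\SL_2(\Z)),\qquad u_k\delta_x=e^{2\pi i\,k\cdot x}\delta_x\quad(k\in\Z^2)
\]
define isometric representations of $\Z^2\rtimes\SL_2(\Z)$ on $\ell_1(\Omega)$ and on $\ell_2(\Omega)$. The subspace $\ell_2(\Omega\setminus\{0\})$ is invariant and has no nonzero $\Z^2$-invariant vectors, so \eqref{EqT} holds on it.

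\section{Automorphisms}\label{SecAut}

This section is devoted to Theorem \ref{ThmL1}. In \S\ref{SubDef} we show that every automorphism has a well behaved lifting on a part of the diagonal. In \S\ref{SubDiag} we deduce that it agrees with an inner automorphism on all the idempotents $\chi_A$, and in \S\ref{SubFix} we treat the automorphisms which fix these idempotents.

\subsection{Automatic definability}\label{SubDef}
Let $\sigma\in\cB(\ell_1(\Omega))$ be the rank one contraction with $\sigma\delta_x=\delta_0$ for all $x\in\Omega$, and put
\[
\cF=\{u_s\mid s\in S\}\cup\{\sigma\}\subseteq\cB(\ell_1(\Omega)).
\]
For $b\in\cB(\ell_1(\Omega))$, let $\hat b=b\otimes1$ be the operator on $\ell_1(\Omega\times\N)$ which acts as $b$ on each $\ell_1(\Omega\times\{m\})$.

The next lemma fails for Hilbert space, whatever finite set is put in place of $\cF$, because there the compact operators have quasicentral approximate units.

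\begin{lemma}\label{LemmaGap}
Let $C=1+2\kappa^{-2}$. Every compact operator $H\colon\ell_1(\Omega)\to\ell_1(\Omega\times\N)$ satisfies
\[
\|H\delta_0\|\leq C\max_{b\in\cF}\|Hb-\hat bH\|.
\]
\end{lemma}

\begin{proof}
Denote the maximum by $\eta$, and let $h(x,y)=\sum_m|(H\delta_x)(y,m)|$. Evaluating $Hu_s-\hat u_sH$ at $\delta_x$, we get
\begin{equation}\label{EqKernel}
\sum_y|h(gx,gy)-h(x,y)|\leq\eta
\quad\text{and}\quad
\sum_y|e^{2\pi i\,k\cdot(y-x)}-1|\,h(x,y)\leq\eta
\end{equation}
for all $x\in\Omega$, $g\in S\cap\SL_2(\Z)$ and $k\in S\cap\Z^2$. For $n\geq1$, the set $\Omega_n=\{x\in\Omega\mid nx=0\}$ has $n^2$ elements and is invariant under $\SL_2(\Z)$. Define
\[
\nu_n(z)=\frac1{n^2}\sum_{x\in\Omega_n}h(x,x+z),\qquad z\in\Omega.
\]
Averaging \eqref{EqKernel} over $\Omega_n$ gives
\[
\sum_z|\nu_n(gz)-\nu_n(z)|\leq\eta
\quad\text{and}\quad
\sum_z|e^{2\pi i\,k\cdot z}-1|\,\nu_n(z)\leq\eta.
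\]
Let $\xi_n\in\ell_2(\Omega\setminus\{0\})$ be the restriction of $\sqrt{\nu_n}$. We have $|\sqrt\alpha-\sqrt\beta|^2\leq|\alpha-\beta|$ for $\alpha,\beta\geq0$, and $|\lambda-1|^2\leq2|\lambda-1|$ for $|\lambda|=1$. Hence $\|u_s\xi_n-\xi_n\|_2^2\leq2\eta$ for all $s\in S$, and \eqref{EqT} yields
\[
\sum_{z\neq0}\nu_n(z)\leq2\kappa^{-2}\eta.
\]
Since $H$ is compact, the function $x\mapsto h(x,x)$ belongs to $c_0(\Omega)$. Therefore $\nu_n(0)\to0$.

Finally, for every $x\in\Omega$,
\[
\|H\delta_0\|=\|H\sigma\delta_x\|\leq\|\hat\sigma H\delta_x\|+\eta\leq\sum_yh(x,y)+\eta.
\]
Averaging over $\Omega_n$ gives $\|H\delta_0\|\leq\nu_n(0)+2\kappa^{-2}\eta+\eta$, and we let $n\to\infty$.
\end{proof}

Define $j_m\colon\ell_1(\Omega)\to\ell_1(\Omega\times\N)$ and $\iota\colon\ell_1\to\ell_1(\Omega\times\N)$ by
\[
j_m\delta_x=\delta_{(x,m)}\quad\text{and}\quad\iota\delta_m=\delta_{(0,m)}.
\]
Let $\iota'\colon\ell_1(\Omega\times\N)\to\ell_1$ be the restriction to $\{0\}\times\N$, so that $\iota'\iota=1$. These operators, together with $\hat b$ for $b\in\cF$, form a countable set of parameters from which every $\chi_A$ can be defined.

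\begin{lemma}\label{LemmaDefinable}
Let $\Phi$ be an automorphism of $\cQ(\ell_1)$, $A\subseteq\N$ and $a\in\cQ(\ell_1)$. Then $a=\Phi(\chi_A)$ if and only if there is $r\in\cQ(\ell_1(\Omega\times\N))$ such that
\begin{enumerate}
\item\label{ItemD1} $r\Phi(\hat b)=\Phi(\hat b)r$ for all $b\in\cF$,
\item\label{ItemD2} $r\Phi(j_m)=\chi_A(m)\Phi(j_m)$ for all $m\in\N$, and
\item\label{ItemD3} $a=\Phi(\iota')r\Phi(\iota)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\Phi^{-1}$, we may assume that $\Phi$ is the identity. The operator $\chi_{\Omega\times A}$ satisfies \eqref{ItemD1} and \eqref{ItemD2}, and $\iota'\chi_{\Omega\times A}\iota=\chi_A$. Subtracting it from another solution, we are reduced to the following statement: if $r$ is an operator such that $r\hat b\sim\hat br$ for all $b\in\cF$ and $rj_m$ is compact for all $m$, then $\iota'r\iota$ is compact.

Fix $\eta>0$. The idempotents $R_N=\chi_{\Omega\times[N,\infty)}$ tend to $0$ strongly and commute with each $\hat b$. Choose $N$ such that $\|R_N(r\hat b-\hat br)\|\leq\eta$ for all $b\in\cF$. For every $m$, the operator $H_m=R_Nrj_m$ is compact, and
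\[
H_mb-\hat bH_m=R_N(r\hat b-\hat br)j_m.
\]
By Lemma \ref{LemmaGap}, $\|R_Nr\iota\delta_m\|=\|H_m\delta_0\|\leq C\eta$ for all $m$. Thus
\[
\|(1-P_N)\iota'r\iota\|=\|\iota'R_Nr\iota\|\leq C\eta.\qedhere
\]
\end{proof}

\begin{proposition}\label{PropLifting}
Let $\Phi$ be an automorphism of $\cQ(\ell_1)$. There are an infinite set $B\subseteq\N$ and a bounded strongly continuous map $\theta\colon\cP(B)\to\cB(\ell_1)$ such that $\theta(\emptyset)=0$, each $\theta(A)$ lifts $\Phi(\chi_A)$, and for every finite $s\subseteq B$,
\begin{equation}\label{EqUniform}
\lim_{N\to\infty}\ \sup_{A\subseteq B}\big\|(1-P_N)\big(\theta(A\triangle s)-\theta(A)\big)\big\|=0.
\end{equation}
\end{proposition}

\begin{proof}
Fix lifts of the countably many classes $\Phi(\hat b)$, $\Phi(j_m)$, $\Phi(\iota)$ and $\Phi(\iota')$. The three conditions in Lemma \ref{LemmaDefinable}, read modulo compact operators, define a Borel set of triples $(A,a,r)$ with $a$ and $r$ operators. So the set of pairs $(A,a)$ such that $a$ lifts $\Phi(\chi_A)$ is analytic. By (B1), there is a Baire measurable $\theta_0\colon\cP(\N)\to\cB(\ell_1)$ such that $\theta_0(A)$ lifts $\Phi(\chi_A)$ for all $A$.

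For a finite $s\subseteq\N$ the operator $\theta_0(A\triangle s)-\theta_0(A)$ is compact. Given $l\geq1$, let $N_{s,l}(A)$ be the least $N$ such that
\[
\big\|(1-P_N)\big(\theta_0(A\triangle s)-\theta_0(A)\big)\big\|\leq1/l.
\]
Since $A\mapsto A\triangle s$ is a homeomorphism, $N_{s,l}$ is Baire measurable. By (B2), there is a comeager set $\cG$ on which $\theta_0$, $\|\theta_0(\cdot)\|$ and all the functions $N_{s,l}$ are continuous. Take $I_k$ and $s_k$ as in (B3), and let $A_0=\bigcup_ks_{2k}$ and $B=\bigcup_kI_{2k+1}$. Then $\{A_0\cup A\mid A\subseteq B\}$ is a compact subset of $\cG$, so $\|\theta_0(\cdot)\|$ and each $N_{s,l}$ are bounded on it. The map $\theta(A)=\theta_0(A_0\cup A)-\theta_0(A_0)$ is as required.
\end{proof}

\subsection{Straightening the diagonal}\label{SubDiag}
The next lemma produces vectors and functionals which detect the individual points of a set $A$ inside $\Phi(\chi_A)$.

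\begin{lemma}\label{LemmaDetect}
Let $\Phi$ be an automorphism of $\cQ(\ell_1)$. There are an infinite set $D\subseteq\N$, a bounded strongly continuous map $\vartheta\colon\cP(D)\to\cB(\ell_1)$ such that each $\vartheta(A)$ lifts $\Phi(\chi_A)$, unit vectors $(y_n)_{n\in D}$ in $\ell_1$, and disjointly supported functionals $(\varphi_n)_{n\in D}$ in $\ell_\infty$ of norm at most $2$, such that
\[
\varphi_n(\vartheta(A)y_n)=\chi_A(n)\quad\text{for all }A\subseteq D\text{ and }n\in D.
\]
\end{lemma}

\begin{proof}
Let $B$ and $\theta$ be given by Proposition \ref{PropLifting}. We choose integers $0=N_0<N_1<\dots$ and elements $n_0<n_1<\dots$ of $B$, in the order $n_0,N_1,n_1,N_2,\dots$, so that for all $A,A'\subseteq B$:
\begin{enumerate}
\item[(a)] if $A\triangle A'\subseteq[n_k,\infty)$, then $\|(\theta(A)-\theta(A'))P_{N_k}\|\leq2^{-k}$;
\item[(b)] if $A\triangle A'\subseteq[0,n_k]$, then $\|(1-P_{N_{k+1}})(\theta(A)-\theta(A'))\|\leq2^{-k}$.
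\end{enumerate}
We can arrange (a) because $A\mapsto\theta(A)P_{N_k}$ is uniformly continuous in norm, and (b) because of \eqref{EqUniform}. Put
\[
D_0=\{n_k\mid k\in\N\},\qquad Q_k=P_{N_{k+1}}-P_{N_k},\qquad p_k=Q_k\theta(\{n_k\})Q_k.
\]
We regard $p_k$ also as an operator on the finite dimensional space $Q_k\ell_1$.

Let $A\subseteq D_0$. By (a) for $k+1$, replacing $A$ with $A\cap[0,n_k]$ changes $(1-P_{N_k})\theta(A)Q_k$ by at most $2^{-k-1}$. By (b) for $k-1$, replacing $A\cap[0,n_k]$ with $A\cap\{n_k\}$ changes it by at most $2^{-k+1}$ (for $k=0$ nothing changes). By (b) for $k$, and since $\theta(\emptyset)=0$, we have $\|(1-P_{N_{k+1}})\theta(\{n_k\})\|\leq2^{-k}$. Altogether,
\[
\|(1-P_{N_k})\theta(A)Q_k-\chi_A(n_k)p_k\|\leq2^{2-k}.
\]
Define $\vartheta(A)$, for $A\subseteq D_0$, by
\[
\vartheta(A)Q_k=P_{N_k}\theta(A)Q_k+\chi_A(n_k)p_k,\qquad k\in\N.
\]
This map is bounded and strongly continuous. The columns of $\vartheta(A)-\theta(A)$ tend to $0$, so $\vartheta(A)$ lifts $\Phi(\chi_A)$. Moreover, $\vartheta(A)$ is block upper triangular, with diagonal blocks $\chi_A(n_k)p_k$.

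\begin{claim}
For infinitely many $k$, the operator $p_k$ has an eigenvalue with real part at least $1/2$.
\end{claim}

\begin{proof}
Suppose not, and let $e=\vartheta(D_0)$. Then $e$ is not compact, while $e^2\sim e$. So $\eta_k=\|(1-P_{N_k})(e^2-e)\|$ tends to $0$. Let $k$ be so large that $\eta_k<1/4$ and the spectrum of $p_j$ lies in the half plane $\{\operatorname{Re}z<1/2\}$ for all $j\geq k$.

For $l>k$, let $x$ be the compression of $e$ to $\ell_1([N_k,N_l))$. By triangularity, $\|x^2-x\|\leq\eta_k$ and the spectrum of $x$ lies in the same half plane. On this spectrum $1-2z$ has positive real part and square $1+4(z^2-z)$. The holomorphic functional calculus therefore gives
\[
x=\tfrac12\Big(1-\sqrt{1+4(x^2-x)}\Big),
\]
where the square root is given by the binomial series. Hence
\[
\|x\|\leq\tfrac12\big(1-\sqrt{1-4\eta_k}\big)\leq2\eta_k.
\]
Every nonzero column of $(1-P_{N_k})e$ is a column of $x$ for some $l$. Thus $\|(1-P_{N_k})e\|\leq2\eta_k$ for all large $k$, and $e$ is compact; contradiction.
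\end{proof}

Let $D$ consist of the $n_k$ with $k$ as in the claim. For such $k$, take a unit eigenvector $y_{n_k}\in Q_k\ell_1$ with $\|p_ky_{n_k}\|\geq1/2$, and a functional $\varphi_{n_k}$ of norm at most $2$, supported in $[N_k,N_{k+1})$, with $\varphi_{n_k}(p_ky_{n_k})=1$. The restriction of $\vartheta$ to $\cP(D)$ is as required.
\end{proof}

\begin{proposition}\label{PropDiagonal}
For every automorphism $\Phi$ of $\cQ(\ell_1)$ there is an invertible $w\in\cQ(\ell_1)$ such that $\Phi(\chi_A)=w\chi_Aw^{-1}$ for all $A\subseteq\N$.
\end{proposition}

\begin{proof}
We use the objects given by Lemma \ref{LemmaDetect}. Each $\eps\in\{-1,1\}^D$ acts diagonally on $\ell_1(D)$ and, after being extended by $0$, on $\ell_1$. The operator
\[
\rho(\eps)=\vartheta(\{n\mid\eps_n=1\})-\vartheta(\{n\mid\eps_n=-1\})
\]
lifts $\Phi(\eps)$. Hence $\rho(\gamma)\rho(\eps)\sim\rho(\gamma\eps)$ for all $\gamma,\eps\in\{-1,1\}^D$. We also have $\varphi_n(\rho(\eps)y_n)=\eps_n$.

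Define $U_0\colon\ell_1(D)\to\ell_1$ and $V_0\colon\ell_1\to\ell_1(D)$ by $U_0\delta_n=y_n$ and $V_0\xi=(\varphi_n(\xi))_{n\in D}$. The second map is bounded since the $\varphi_n$ have disjoint supports. Put
\[
U=\int\rho(\eps)U_0\,\eps\,d\eps\quad\text{and}\quad V=\int\eps\,V_0\rho(\eps)\,d\eps.
\]
By Lemma \ref{LemmaAverage} and the invariance of Haar measure,
\[
\rho(\gamma)U\sim\int\rho(\gamma\eps)U_0\,\eps\,d\eps=U\gamma,
\]
and in the same way $V\rho(\gamma)\sim\gamma V$. By linearity,
\begin{equation}\label{EqIntertwine}
\Phi(\chi_A)U=U\chi_A\quad\text{and}\quad V\Phi(\chi_A)=\chi_AV\quad\text{for all }A\subseteq D.
\end{equation}
Another application of Lemma \ref{LemmaAverage} gives
\[
VU=\int\eps\,V_0\rho(\eps)U\,d\eps\sim\int\eps\,V_0U\eps\,d\eps.
\]
The last operator is the diagonal part of $V_0U$. Its $n$-th entry is $\int\eps_n\varphi_n(\rho(\eps)y_n)\,d\eps=1$. So $VU\sim1$.

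\begin{claim}
$UV=\Phi(\chi_D)$.
\end{claim}

\begin{proof}
By \eqref{EqIntertwine}, the idempotent $z=\Phi^{-1}(UV)$ satisfies $z=\chi_Dz\chi_D$ and commutes with $\chi_A$ for all $A\subseteq D$. So it commutes with $\chi_A$ for all $A\subseteq\N$. By Lemma \ref{LemmaJP}, $z$ has a diagonal lift. Being idempotent, $z=\chi_{D'}$ for some $D'\subseteq D$. In $\cQ(\ell_1(D))$ we have
\[
\chi_{D'}=\chi_{D'}VU=V\Phi(\chi_{D'})U=VUVU=1,
\]
so $D\setminus D'$ is finite.
\end{proof}

Let $s\in\cB(\ell_1)$ be the isometry onto $\ell_1(D)$ induced by a bijection $\N\to D$, and let $t\in\cB(\ell_1)$ satisfy $ts=1$ and $st=\chi_D$. By the claim and \eqref{EqIntertwine}, $w=\Phi(t)Us$ is invertible in $\cQ(\ell_1)$, with inverse $tV\Phi(s)$. For $A\subseteq\N$, the operator $s\chi_At$ is the characteristic function of a subset of $D$. Hence
\[
w\chi_Aw^{-1}=\Phi(t)U(s\chi_At)V\Phi(s)=\Phi(t)\Phi(s\chi_At)\Phi(\chi_D)\Phi(s)=\Phi(\chi_A).\qedhere
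\]
\end{proof}

\subsection{Automorphisms fixing the diagonal}\label{SubFix}
Define the summation operators $\Sigma_1,\Sigma_2\colon\ell_1(\N^2)\to\ell_1$ by
\[
\Sigma_1\delta_{(i,j)}=\delta_i\quad\text{and}\quad\Sigma_2\delta_{(i,j)}=\delta_j.
\]
For $c\in\ell_\infty(\N^2)$ and $a\in\cB(\ell_1)$, let $c*a$ be the operator with entries $c(i,j)a(i,j)$. Note that $\|c*a\|\leq\|c\|_\infty\|a\|$.

\begin{proposition}\label{PropFix}
Let $\Phi$ be an automorphism of $\cQ(\ell_1)$ with $\Phi(\chi_A)=\chi_A$ for all $A\subseteq\N$. Then $\Phi$ is conjugation by an invertible element of $\ell_\infty$. If $\Phi$ also fixes $\Sigma_1$ and $\Sigma_2$, then $\Phi$ is the identity.
\end{proposition}

\begin{proof}
By Lemma \ref{LemmaClassical}\eqref{ItemCont}, $\Phi$ fixes all diagonal operators. We have $\chi_A\Sigma_1=\Sigma_1\chi_{A\times\N}$ for all $A$, and the same relation holds for $\Phi(\Sigma_1)$. By Lemma \ref{LemmaJP}, $\Phi(\Sigma_1)=\Sigma_1c_1$ for some $c_1\in\ell_\infty(\N^2)$.

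Suppose that $c_1(i_n,j_n)\to0$ along a sequence with $i_0<i_1<\dots$, and let $L=\{(i_n,j_n)\mid n\in\N\}$. Then $\Sigma_1\chi_L$ is not compact, whereas $\Phi(\Sigma_1\chi_L)=\Sigma_1c_1\chi_L=0$. This is impossible. So $c_1$ is bounded away from $0$ on $[N,\infty)\times\N$ for some $N$. Redefining $c_1$ to be $1$ on $[0,N)\times\N$ changes $\Sigma_1c_1$ by an operator of finite rank, so we may assume that $c_1$ is invertible. Symmetrically, $\Phi(\Sigma_2)=\Sigma_2c_2$ with $c_2\in\ell_\infty(\N^2)$ invertible. Let $c=c_1/c_2$.

\begin{claim}\label{ClaimSchur}
$\Phi(a)=c*a$ for all $a\in\cB(\ell_1)$.
\end{claim}

\begin{proof}
Define $\tilde a\colon\ell_1\to\ell_1(\N^2)$ by $\tilde a\delta_j=\sum_ia(i,j)\delta_{(i,j)}$. Then $a=\Sigma_1\tilde a$ and $\chi_{\N\times A}\tilde a=\tilde a\chi_A$ for all $A$. By Lemma \ref{LemmaJP}, $\Phi(\tilde a)=\tilde b$ for some $b\in\cB(\ell_1)$.

For each $L\subseteq\N^2$ the operator $\Sigma_2\chi_L\tilde a$ is diagonal, hence fixed by $\Phi$. So $\Sigma_2\chi_L(c_2\tilde b-\tilde a)$ is compact. Writing $d=c_2*b-a$, this means that
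\[
\lim_{j\to\infty}\ \sum_{i:\,(i,j)\in L}d(i,j)=0.
\]
Looking at the signs of real and imaginary parts, we can choose $L$ so that, for every $j$, this sum has modulus at least $\frac14\sum_i|d(i,j)|$. Therefore the columns of $c_2\tilde b-\tilde a$ tend to $0$, and $\tilde b\sim c_2^{-1}\tilde a$. We conclude that $\Phi(a)=\Sigma_1c_1\tilde b=\Sigma_1c\,\tilde a=c*a$.
\end{proof}

If $\Phi$ fixes $\Sigma_1$ and $\Sigma_2$, we can take $c_1=c_2=1$, and the last assertion follows.

In general, let $(i_n)_n$, $(j_n)_n$ and $(l_n)_n$ be strictly increasing sequences. Let $a\delta_{j_n}=\delta_{i_n}$ and $a'\delta_{l_n}=\delta_{j_n}$, with all other columns equal to $0$. By Claim \ref{ClaimSchur}, $c*(aa')\sim(c*a)(c*a')$, that is, $c(i_n,l_n)-c(i_n,j_n)c(j_n,l_n)\to0$. As the sequences were arbitrary,
\[
c(i,l)-c(i,j)c(j,l)\to0\quad\text{as }\min\{i,j,l\}\to\infty.
\]
Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$ and let $f(i)=\lim_{l\to\mathcal U}c(i,l)$. Then $f$ is invertible in $\ell_\infty$, and $c'(i,j)=c(i,j)-f(i)/f(j)$ tends to $0$ as $\min\{i,j\}\to\infty$. For every $a\in\cB(\ell_1)$ we get
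\[
\|(1-P_N)(c'*a)(1-P_N)\|\to0,
\]
so $c'*a$ is compact. Thus $\Phi(a)=c*a=faf^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmL1}]
Let $\Phi$ be an automorphism and let $w$ be given by Proposition \ref{PropDiagonal}. The automorphism $a\mapsto w^{-1}\Phi(a)w$ is inner by Proposition \ref{PropFix}, and hence so is $\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorCountable}]
Let $\mathcal D$ consist of $\hat b$ for $b\in\cF$, $j_m$ for $m\in\N$, $\iota$, $\iota'$, $\Sigma_1$ and $\Sigma_2$. An automorphism fixing $\mathcal D$ pointwise fixes every $\chi_A$ by Lemma \ref{LemmaDefinable}, so it is the identity by Proposition \ref{PropFix}. If $x$ commutes with $\mathcal D$, apply this to conjugation by $x+\lambda$ for a large scalar $\lambda$. It follows that $x$ is central. The center of a simple unital Banach algebra is $\C$.
\end{proof}

\section{Isomorphisms}\label{SecIso}

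We now prove Theorems \ref{ThmIso} and \ref{ThmWeak} together. Throughout this section, $\cI$ is either $\cK$ or $\cW$, and $\cQ_\cI(E,F)=\cB(E,F)/\cI(E,F)$. By Schur's theorem, $\cQ_\cI(E,\ell_1)=\cQ(E,\ell_1)$ for every $E$. By the open mapping theorem, if $q$ is surjective and $aq\in\cI$, then $a\in\cI$.

We fix a nonzero separable Banach space $X$ isomorphic to $\ell_1(X)$, a surjective operator $q\colon\ell_1\to X$, a Banach space $Y$ containing a complemented copy of $\ell_1$, and an algebra isomorphism $\Phi\colon\cQ_\cI(X)\to\cQ_\cI(Y)$.

In \cite[\S3.1]{BV}, a vector is treated as a rank one operator, and the implementing operator is obtained by applying the homomorphism to it. Here the role of vectors is played by operators defined on $\ell_1$, and Theorem \ref{ThmL1} replaces the fact that $\C$ has no nontrivial algebra automorphisms.

\begin{lemma}\label{LemmaCorner}
There is a linear bijection $\Lambda\colon\cQ_\cI(\ell_1,X)\to\cQ_\cI(\ell_1,Y)$ such that
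\begin{equation}\label{EqModule}
\Lambda(acb)=\Phi(a)\Lambda(c)b
\end{equation}
for all $a\in\cQ_\cI(X)$, $c\in\cQ_\cI(\ell_1,X)$ and $b\in\cQ(\ell_1)$.
\end{lemma}

\begin{proof}
All equations in this proof hold modulo $\cI$. Both spaces contain complemented copies of $\ell_1$, so we can choose $i_X\colon\ell_1\to X$ and $p_X\colon X\to\ell_1$ with $p_Xi_X=1$, and likewise $i_Y$ and $p_Y$. As $qp_X$ is surjective, $\Phi^{-1}(i_Yp_Y)qp_X\neq0$. Hence $p_Y\Phi(qp_X)\neq0$. By Lemma \ref{LemmaClassical}\eqref{ItemFactor}, there are $b_0\in\cB(\ell_1)$ and $c_0\in\cB(\ell_1,Y)$ with $b_0p_Y\Phi(qp_X)c_0=1$. Let
\[
u_0=\Phi(i_Xp_X)c_0\quad\text{and}\quad v_0=b_0p_Y\Phi(qp_X).
\]
Then $v_0u_0=1$, and $e=\Phi^{-1}(u_0v_0)$ is a nonzero idempotent with $e=i_Xp_X\,e\,i_Xp_X$. Apply Lemma \ref{LemmaClassical}\eqref{ItemIdem} to $p_Xei_X$, and compose the resulting factors with $i_X$ and $p_X$. This gives $i\colon\ell_1\to X$ and $p\colon X\to\ell_1$ with $pi=1$ and $ip=e$.

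The map $b\mapsto ibp$ is an isomorphism of $\cQ(\ell_1)$ onto the corner of $e$, and $b\mapsto u_0bv_0$ is an isomorphism onto the corner of $\Phi(e)$. So $b\mapsto v_0\Phi(ibp)u_0$ is an automorphism of $\cQ(\ell_1)$. By Theorem \ref{ThmL1}, it is conjugation by some $w$. With $u=u_0w$ and $v=w^{-1}v_0$, we have
\[
vu=1\quad\text{and}\quad\Phi(ibp)=ubv\quad\text{for all }b\in\cQ(\ell_1).
\]
Define $\Lambda(c)=\Phi(cp)u$. Then
\[
\Lambda(acb)=\Phi(a)\Phi(cp)\Phi(ibp)u=\Phi(a)\Lambda(c)b,
\]
and $d\mapsto\Phi^{-1}(dv)i$ is the inverse of $\Lambda$.
\end{proof}

\begin{lemma}\label{LemmaSpatial}
Let $\Lambda\colon\cQ_\cI(\ell_1,X)\to\cQ_\cI(\ell_1,Y)$ be a linear map satisfying \eqref{EqModule}. There is $T\in\cB(X,Y)$ such that $\Lambda(c)=Tc$ for all $c\in\cQ_\cI(\ell_1,X)$ and $\Phi(a)T=Ta$ for all $a\in\cQ_\cI(X)$.
\end{lemma}

\begin{proof}
Let $q'\colon\ell_1\to Y$ lift $\Lambda(q)$. The main point is the following.

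\begin{claim}
There is $k_0\in\cI(\ell_1,Y)$ such that $q'+k_0$ vanishes on $\ker q$.
\end{claim}

\begin{proof}
We identify $\ell_1(\ell_1)=\ell_1(\N^2)$ with $\ell_1$ as in \S\ref{SecPrelim}, and we let $\iota_n\colon\ell_1\to\ell_1(\ell_1)$ be the inclusion of the $n$-th summand. Fix an isomorphism $J\colon\ell_1(X)\to X$, and define $\hat q\colon\ell_1(\ell_1)\to X$ by $\hat q((\xi_n)_n)=J((q\xi_n)_n)$. Let $G\colon\ell_1(\ell_1)\to Y$ lift $\Lambda(\hat q)$.

For $z\in\ker q$, let $b_z\colon\ell_1\to\ell_1(\ell_1)$ be given by $b_z\delta_n=\iota_nz$. Since $\hat qb_z=0$, \eqref{EqModule} shows that $Gb_z\in\cI$. So $\{G\iota_nz\mid n\in\N\}$ is relatively weakly compact. The space $\ker q$ is separable and the operators $G\iota_n$ are uniformly bounded. By the Eberlein--\v{S}mulian theorem and a diagonal argument, there are $n_0<n_1<\dots$ such that $(G\iota_{n_l}z)_l$ converges weakly for every $z\in\ker q$. Putting $\Delta_l=\iota_{n_{2l}}-\iota_{n_{2l+1}}$, we have
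\begin{equation}\label{EqWeakNull}
G\Delta_lz\to0\quad\text{weakly, for all }z\in\ker q.
\end{equation}

We now choose a summation operator adapted to this subsequence. Define $\Sigma\colon\ell_1(\ell_1)\to\ell_1$ and $a_0\in\cB(X)$ by
\[
\Sigma((\xi_n)_n)=\sum_l\xi_{n_{2l}}\quad\text{and}\quad a_0J((x_n)_n)=\sum_lx_{n_{2l}}.
\]
Then $a_0\hat q=q\Sigma$, and $\Sigma\Delta_l=1$ for all $l$. Let $F\in\cB(Y)$ lift $\Phi(a_0)$. By \eqref{EqModule}, the operator $k=FG-q'\Sigma$ belongs to $\cI$. As operators,
\begin{equation}\label{EqFG}
FG\Delta_l=q'+k\Delta_l\quad\text{for all }l.
\end{equation}
Let $K$ be the norm closure of the image of the unit ball under $k$. This set is weakly compact, and it is norm compact if $\cI=\cK$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$, and let $k_0\xi$ be the weak limit of $k\Delta_l\xi$ along $\mathcal U$. The operator $k_0$ maps the unit ball into $2K$, so $k_0\in\cI$. By \eqref{EqWeakNull} and \eqref{EqFG}, $q'z+k_0z=0$ for all $z\in\ker q$.
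\end{proof}

By the claim, $q'+k_0=Tq$ for some $T\in\cB(X,Y)$, so $\Lambda(q)=Tq$. Every operator $c\colon\ell_1\to X$ is of the form $qb$ with $b\in\cB(\ell_1)$, as one sees by lifting its columns. Hence $\Lambda(c)=\Lambda(q)b=Tc$. Finally,
\[
\Phi(a)Tq=\Lambda(aq)=Taq
\]
for all $a$, and $q$ is surjective. So $\Phi(a)T=Ta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIso}]
Take $\cI=\cK$. By Lemmas \ref{LemmaCorner} and \ref{LemmaSpatial}, there is $T\in\cB(X,Y)$ such that $\Phi(a)T=Ta$ for all $a$, and $c\mapsto Tc$ is a bijection $\cQ(\ell_1,X)\to\cQ(\ell_1,Y)$. It remains to see that $T$ is Fredholm, which is a standard consequence (cf. \cite{BHW}).

Injectivity says that a bounded sequence $(x_n)_n$ in $X$ is relatively compact whenever $(Tx_n)_n$ is. So $\ker T$ is finite dimensional, and $T$ is bounded below on a closed complement of $\ker T$. In particular, $T(X)$ is closed. Surjectivity shows that every bounded sequence in $Y$ has relatively compact image in $Y/T(X)$. So $Y/T(X)$ is finite dimensional.
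\end{proof}

\begin{proof}[Proof of Corollary \ref{CorIso}]
For (1), apply Theorem \ref{ThmIso} with $Y=X$, and use the additivity of the index. For (2), suppose that $\cQ(X)$ and $\cQ(Y)$ are isomorphic. By Theorem \ref{ThmIso}, $Y$ is isomorphic to the direct sum of a finite dimensional space and a closed subspace of $X$ of finite codimension. Since $X$ contains a complemented copy of $\ell_1$, it is isomorphic to $X\oplus\C$, and hence to its closed subspaces of finite codimension. So $Y$ is isomorphic to $X$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWeak}]
We may assume that the spaces are nonzero. Take $\cI=\cW$, let $\Lambda$ be given by Lemma \ref{LemmaCorner}, and let $T$ be given by Lemma \ref{LemmaSpatial}. The map $\Lambda^{-1}$ satisfies \eqref{EqModule} for $\Phi^{-1}$, and now the hypotheses are symmetric in $X$ and $Y$. So Lemma \ref{LemmaSpatial} also gives $T'\in\cB(Y,X)$ with $\Lambda^{-1}(d)=T'd$ for all $d$. Modulo $\cW$ we have $T'Tq=q$, and hence $T'T=1$. Using a surjection $\ell_1\to Y$, we get $TT'=1$ in the same way. Therefore $\Phi(a)=TaT'$ for all $a$.
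\end{proof}

\end{document}
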